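\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bounds for Codes Below the Linear Programming Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exponential rate of Delsarte's linear programming bound is known exactly for spherical and binary codes. We prove that spherical codes of any fixed acute minimal angle are exponentially smaller than this bound. The same holds for binary codes of any fixed relative distance between $1/2-1/\pi$ and $1/2$. In particular we obtain new asymptotic upper bounds for kissing numbers and one-sided kissing numbers. The gain in the exponent is not computed.
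\end{abstract}

\section{Introduction}

The best general asymptotic bounds for codes come from Delsarte's linear program (LP) \cite{Del,DGS}. Musin \cite{Mus} rewrote this program as a semidefinite program $SDP_0$ in power sums of distances and proved that $SDP_0=LP$. With further semidefinite constraints he improved the LP bounds for the one-sided kissing numbers $B(n)$, $4\le n\le 9$. Schrijver \cite{Schr} and Bachoc and Vallentin \cite{BV,BVcap} improved many LP bounds by three-point constraints, and \cite{BVcap} proves $B(8)=183$. These are computations in fixed dimensions.

In high dimensions the exponents of \cite{MRRW,KL} were lowered in 2026 by OpenAI \cite{OAI}, still within the LP method. Salmon \cite{Sal} then found the exact rate of the LP bound for binary and spherical codes, so no choice of polynomial can lower it further. Very recently Zubrilina \cite{Zub} improved the Cohn--Elkies bound for Euclidean sphere packings by an exponential factor. Since a code in a small cap is nearly a Euclidean packing, this also improves the LP rate for spherical codes of sufficiently small angle. We know of no earlier improvement of the LP rate for unrestricted kissing configurations or for binary codes.

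In this paper we show that the LP rate is attained by spherical codes at no acute angle, and by binary codes at no distance where this rate lies strictly between $0$ and $1/2$ bit. The proof has two parts. First, if a code attains the LP rate, then its inner products, even after reweighting, are biased at a continuum of frequencies. Second, bias at two close frequencies is impossible: it produces a bilinear form of small determinant with too little cancellation.

Several ingredients have earlier sources. The complex Laplace transform, the obstacle problem behind Section 3 and the elliptic parameters appear in \cite{Sal}, where they give lower bounds for the LP. Test functions given by contour integrals and saddle points are used in \cite[Chapter 1]{OAI}. The dichotomy between cancellation and its failure in a sum over pairs, followed by localization around a point, appears in \cite{Zub}. Lemma \ref{sieve} is a Gaussian form of the double large sieve \cite{BI}.

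The paper is organized as follows. Section 2 recalls the LP rate and states the main theorem. Section 3 constructs an extremal curve. Section 4 describes distance distributions that attain the LP rate. Section 5 shows that no code has such a distribution. Section 6 applies the result to kissing numbers and lists what remains open.

\section{The linear programming bounds for codes}

We consider two families of spaces ${\bf M}_n$, both consisting of unit vectors in ${\bf R}^d$. An {\em $s$-code} is a subset in which distinct points have inner product at most $s$. Its largest size is $A({\bf M}_n,s)$. Let $\Phi_k$ be the zonal spherical functions, with $\Phi_k(1)=1$. All matrices $(\Phi_k(\ip{x_i}{x_j}))$ are positive semidefinite. For the inner products $\tau$ that occur in ${\bf M}_n$ write
$$e^{nz\tau}=\sum_k c_k(z)\Phi_k(\tau),\qquad \alpha=k/n .$$
In each space we define a function $g_\alpha(z)$, and we put $t_\alpha=g_\alpha'$ and $\psi=g_0$.

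\medskip

\noindent{\em Example 1:} ${\bf M}_n=\{\pm n^{-1/2}\}^n$, $d=n$. An $s$-code is a binary code of relative distance at least $(1-s)/2$. Here $c_k=\binom nk\cosh^{n-k}z\,\sinh^kz$, and with $\omega=\tanh z$,
$$g_\alpha=(1-\alpha)\ln\frac{\cosh z}{1-\alpha}+\alpha\ln\frac{\sinh z}{\alpha},\qquad t_\alpha=(1-\alpha)\omega+\frac\alpha\omega .$$

\noindent{\em Example 2:} ${\bf M}_n={\bf S}^{n+1}$, $d=n+2$. We take $n=2\nu$ even, which does not affect rates. By \cite[10.23.9]{DLMF},
$$c_k=\Gamma(\nu)\Big(\frac2{nz}\Big)^{\nu}(\nu+k)\binom{k+n-1}{k}I_{\nu+k}(nz).$$
With $\ell=\alpha+\frac12$ and $r_\alpha=\sqrt{\ell^2+z^2}$, put
$$g_\alpha=(1+\alpha)\ln(1+\alpha)+\alpha\ln\frac z\alpha+r_\alpha-\frac12-\ell\ln(\ell+r_\alpha),\qquad t_\alpha=\frac{r_\alpha-1/2}{z}.$$

\medskip

In both examples $c_k(-z)=(-1)^kc_k(z)$, and uniformly for bounded $\alpha$,
\begin{equation}\label{ck}
|c_k(z)|\le e^{n\Re g_\alpha(z)+o(n)},\qquad c_k(z)=A_k\,b_\alpha(z)\,e^{ng_\alpha(z)}(1+o(1)).
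\end{equation}
The inequality holds for $\Re z\ge0$; we extend $\Re g_\alpha$ evenly. The asymptotic formula holds near compact subsets of the positive axis, with $0<A_k=e^{o(n)}$ and $b_\alpha$ holomorphic and positive on that axis. In Example 2 these are Kapteyn's inequality and Debye's expansion \cite[10.14.8, 10.41.3]{DLMF}.

On the positive axis $\partial t_\alpha/\partial\alpha>0$, and $c_k/c_0$ is nondecreasing (in Example 2 because $I_{\mu+1}/I_\mu$ increases). We have $g_\alpha(\xi_\alpha)=\xi_\alpha$, where $\xi_\alpha=\artanh\frac\alpha{1-\alpha}$ in Example 1 and $\xi_\alpha=\alpha(1+\alpha)$ in Example 2. In Example 1, $\xi_{1/2}=\infty$ and the equality is meant in the limit. The function $\psi$ is even, with $\psi(0)=0$ and $0<\psi''\le1$ on ${\bf R}$. The relation $t=\psi'(\xi)$ means $\xi=\artanh t$ in Example 1 and $\xi=t/(1-t^2)$ in Example 2.

Let $K,E$ be the complete elliptic integrals of modulus $\kappa\in(0,1)$, and $K',E'$ those of modulus $\kappa'=\sqrt{1-\kappa^2}$. In Example 1 put
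$$s=\frac{2(E-\kappa'^2K)}{\pi\kappa},\qquad R(s)=\frac{\ln2}2-\frac{\ln\kappa}4-\frac{\kappa'^2KK'}{2\pi},$$
and in Example 2 put
$$s=\frac{K-E}{\kappa K},\qquad R(s)=\frac12+\frac12\ln\frac K\pi+\frac{\ln\kappa}4+\frac{K((1+\kappa^2)K'-2E')}{2\pi}.$$
As $\kappa$ increases, $s$ increases through $(0,2/\pi)$ and $(0,1)$ respectively. From here on $s$ lies in these ranges.

\begin{theorem}[Salmon {\cite[Theorem 1.1]{Sal}}]\label{salmon}
The optimal Delsarte bound for $A({\bf M}_n,s)$ is $e^{nR(s)+o(n)}$.
\end{theorem}

We use this theorem only to interpret our main result.

\begin{theorem}\label{main}
For binary codes with $0<s<2/\pi$, and for spherical codes with $0<s<1$, there is $c(s)>0$ such that for all large $n$
$$A({\bf M}_n,s)\le e^{n(R(s)-c(s))}.$$
\end{theorem}

\section{An extremal curve}

We write $v=x+ih$. Let $\Sigma$ be the strip $0\le h\le K'$. Its sides $h=0$ and $h=K'$ are the {\em bottom} and the {\em top}. Let $Q$ and $Q_2$ be the rectangles cut from $\Sigma$ by $0\le x\le K$ and $0\le x\le 2K$. The maximum principle and Hopf's lemma give the following fact.

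\begin{lemma}\label{mono}
Let $f$ be nonconstant and holomorphic on a closed rectangle, with $\Im f\ge0$ on the boundary. Then $\Im f>0$ inside. Along a boundary arc where $f$ is real, $f$ strictly increases in the counterclockwise direction, and $f'\neq0$ except possibly at corners.
\end{lemma}

\begin{theorem}\label{curve}
There are functions $z(v),t(v)$, holomorphic near $\Sigma$ and continuous in $s$, which are real for imaginary $v$, change sign under $v\mapsto v+2K$, and have these properties.

(a) $z$ maps $Q$ into the closed first quadrant minus $0$, and $\Re t_\alpha(z)\ge0$ on $Q$. Inside $Q_2$ we have $\Im t<0$.

(b) On the bottom $t=\psi'(\Re z)$. For $0\le x\le K$, $t$ decreases from $s$ to $0$, and $\lambda=\Im z$ has $\lambda'>0$ except at $x=K$.

(c) Going up the left side, $z$ decreases from $z_0$ to $z_1$, and $t$ increases from $s$ to $1$. There $t=t_{\alpha(v)}(z)$, where $\alpha(v)$ increases from $0$ to a value $\alpha_*$ with $\xi_{\alpha_*}=z_1$. The derivatives of $z$ and $\alpha$ are nonzero for $0\le h<K'$, and that of $t$ for $0<h<K'$.

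(d) On the top of $Q$, $t=t_{\alpha(v)}(z)$, where $\alpha(v)\ge\alpha_*$ attains $T(z):=\max_\alpha\Re g_\alpha(z)$. On the top of $Q_2$, $\Re z$ decreases.

(e) For $0\le\alpha\le\alpha_*$ we have $\Re\big((t_\alpha(z)-t)z'\big)\le0$ on the top and bottom of $Q$, strictly on the open bottom.

(f) Let $U(v)=\psi(z_0)+\int_0^vt\,dz$ and $W=\Re U$. Then $W=\psi(\Re z)$ on the bottom and $W=T(z)-R(s)$ on the top.
\end{theorem}

\begin{proof}
We use Jacobi's functions of modulus $\kappa$ and his zeta function $Z$, with $Z'=\dn^2-E/K$. At $v=x+iK'$ the functions $\sn,\cn,\dn,Z$ equal
$$\frac1{\kappa\sn x},\qquad\frac{-i\dn x}{\kappa\sn x},\qquad\frac{-i\cn x}{\sn x},\qquad Z(x)+\frac{\cn x\dn x}{\sn x}-\frac{i\pi}{2K}.$$
The symmetries will be evident from the formulas. They make $z$ and $t$ purely imaginary on the right side of $Q$. On the bottom, (e) follows from (b) once we show
\begin{equation}\label{bot}
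\Re t_\alpha(z)\ge t,\qquad\Im t_\alpha(z)>0\qquad(0<x<K,\ \alpha\le\alpha_*).
\end{equation}
By (b) and (d), $W=\psi(\Re z)$ on the bottom and $T-W$ is constant on the top. So for (f) it suffices to integrate $t\,dz$ from $K$ to $K+iK'$. Put $\Delta=\dn(\cdot,\kappa')$. We need the classical integrals over $[0,K']$
$$\int\ln\Delta=\tfrac12K'\ln\kappa,\qquad\int\Delta^2\ln\Delta=\tfrac12(1+\kappa^2)K'-E'+\tfrac12E'\ln\kappa .$$
With Legendre's relation they give $\int(\Delta^2-1+E/K)=\pi/2K$ and
$$Y:=\int(\Delta^2-1+E/K)\ln\Delta=\tfrac12(1+\kappa^2)K'-E'+\frac{\pi\ln\kappa}{4K}.$$

\medskip

\noindent{\bf 1. Binary codes.} Put
$$t=\frac{2K}\pi\Big(\kappa\cn v-\frac{Z(v)\dn v}{\kappa\sn v}\Big),\qquad u=\frac{i\kappa\sn v}{1+\dn v},$$
$$\beta=\dn v+i\kappa t\sn v,\qquad\alpha(v)=\frac{1-\beta}2 .$$
On the bottom $t$ is real, $t(0)=s$, and $u=i\tan\lambda$ with $\sin2\lambda=\kappa\sn x$, $|\lambda|<\pi/4$. On the top, with $e^{i\varphi}=\cn x+i\sn x$,
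$$u=-e^{-i\varphi},\qquad t=\cos\varphi-i\beta\sin\varphi,\qquad\beta=\frac{2K}\pi\Big(\dn x-\frac{Z(x)\cn x}{\sn x}\Big).$$
So the singularities of $t,u,\beta$ on the top are removable. There $\beta>0$, since $\sn\dn/\cn-Z$ has derivative $\kappa'^2\sn^2/\cn^2+E/K>0$. Lemma \ref{mono} for $-t$ on $Q_2$ gives the claims about $t$.

Now $\Im\beta\ge0$ on the bottom of $Q$, and $\beta$ is real on the other sides. Hence $\alpha(v)$ increases from $0$ up the left side, along the top and down the right side. In particular $0<\alpha<1/2$ on the top.

Thus $|u|\le1$ on $\Sigma$, and $|t|<1$ except at the points $iK'+2K{\bf Z}$. Put $\omega=(t+u)/(1+tu)$. On the bottom $\omega=\tanh(\artanh t+i\lambda)$, and on the top $\omega=e^{i\varphi}\alpha/(1-\alpha)$. So $\omega$ is holomorphic with $|\omega|<1$, and we put $z=\artanh\omega$. The identity $\alpha(v)(1-\omega^2)=\omega(t-\omega)$ holds on the bottom, hence everywhere. It says that $t=t_{\alpha(v)}(z)$, and it shows that $\omega\ne0$ on the vertical sides. Thus $\omega$ maps $\partial Q$, and hence $Q$, into the first quadrant. This gives (a)--(c), by Lemma \ref{mono} for $z$ and direct differentiation at $v=0$. It also gives the first part of (d), since $T=\ln(|\cosh z|+|\sinh z|)$ is attained when $\alpha/(1-\alpha)=|\omega|$.

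The function $\Xi=\omega(1+u^2)/(1+\omega^2u^2)$ equals $\tanh(2\Re z)$ on the top and is real on the vertical sides of $Q_2$. On the bottom of $Q_2$ it equals $(1-\tan^2\lambda)/(\omega^{-1}-\omega\tan^2\lambda)$, so $\Im\Xi\ge0$. Lemma \ref{mono} completes (d).

On the top the expression in (e) is $(\alpha-\alpha(v))\,\partial_x\ln|\omega|\le0$. For (\ref{bot}), first note $\Re t_\alpha\ge\Re\omega\ge\tanh\Re z=t$. Next, $H=\omega(t-u)/(1-tu)$ equals $|\omega|^2$ on the bottom and is real on the vertical sides of $Q$. On the top
$$\arg H=2\varphi-\arctan((1-\alpha)\tan\varphi)-\arctan(\alpha\tan\varphi)\in[0,\pi].$$
By Lemma \ref{mono}, $|\omega|^2>H(iK')=\alpha_*/(1-\alpha_*)$ on the bottom. Hence $\Im t_\alpha=(1-\alpha-\alpha|\omega|^{-2})\Im\omega>0$.

Finally $dz=dt/(1-t^2)+\frac i2\kappa\cn v\,dv$, and $T=\frac12\ln\frac2{1-t^2}$ at $K+iK'$. We have $\kappa\sn(K+ih)=\Delta(K'-h)$. Integrating the term $Z\,(\ln\sn)'$ by parts gives
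$$T-W=\frac{\ln2}2-\frac{i\kappa}2\int_K^{K+iK'}t\cn v\,dv=\frac{\ln2}2+\frac K\pi(\kappa^2K'-E'-Y)=R(s).$$

\medskip

\noindent{\bf 2. Spherical codes.} Put $b=K/\pi$ and
$$y=-i\kappa b\sn v,\quad w=-ibZ(v),\quad t=\frac wy,\quad z=\frac t{1-t^2}-y,\quad\Lambda=w+w^2-y^2 .$$
Then $\Lambda=zy(1-t^2)=(zt+\frac12)^2-z^2-\frac14$. On the bottom $t$ is real, $t(0)=s$, and $\lambda=\kappa b\sn x$. On the top
$$y=-ib/\sn x,\qquad w=-\tfrac12-i\rho,\qquad\rho=b\big(Z(x)+\cn x\dn x/\sn x\big),$$
so $\Im t=-\sn x/2b$. Lemma \ref{mono} for $-t$ on $Q_2$ gives the claims about $t$, and shows that $t=\pm1$ only on $iK'+2K{\bf Z}$. At $iK'$ we have $t=1$ and $y-w=\frac12$. Therefore $\Lambda$ and $z=\Lambda/((y-w)(1+t))$ are regular there, and $z_1=\Lambda(iK')$.

On the bottom of $Q$, $\Im\Lambda=-\lambda t\le0$, and $\Lambda$ is real on the other sides. So $\Lambda$ increases from $0$ up the left side, along the top and down the right side. On these sides define $\alpha(v)\ge0$ by $\alpha(1+\alpha)=\Lambda$. On the top $\ell^2+\rho^2=b^2/\sn^2x$, so we may put
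$$e^{i\varphi}=(\rho+i\ell)\sn x/b,\qquad\omega=e^{i\varphi}\alpha/(1+\alpha).$$
The angle $\varphi$ increases from $0$ to $\pi/2$, because $\ell\sn x$ increases and $\rho\ge0$. Substitution gives
$$t=\cos\varphi-\frac{i\sin\varphi}{2\ell},\qquad z=\frac{2\ell\omega}{1-\omega^2},\qquad zt+\frac12=\ell\,\frac{1+\omega^2}{1-\omega^2}=r_{\alpha(v)} .$$
So $t=t_{\alpha(v)}(z)$. The derivative $\partial_\alpha\Re g_\alpha=\ln\frac{1+\alpha}\alpha+\ln\big|\frac z{\ell+r_\alpha}\big|$ decreases in $\alpha$ and vanishes at $\alpha(v)$. This proves the first part of (d), with $T=\Re(zt)+\frac12\ln|y(1-t^2)|$. The formula $z=\Lambda/(y(1-t^2))$ shows that $z>0$ on the left side and $z/i>0$ on the right side. Now (a)--(c) follow as before, except for the sign of $\Re t_\alpha$, which is treated below.

Let $f=\Lambda/y=z(1-t^2)$. It equals $t+i\lambda(1-t^2)$ on the bottom and $i\Lambda\sn x/b$ on the top. On the left side $0\le f<1$. So $f\neq\pm1$ on $Q_2$, by Lemma \ref{mono}. The function $\Xi=f(w+\frac12)/(1-f^2)$ is therefore holomorphic. It equals $\Re z$ on the top and is real on the vertical sides of $Q_2$. On the bottom of $Q_2$
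$$|1-f^2|^2\,\Im\Xi=\tfrac12\lambda(1-t^2)^2\big(1+\lambda^2(1+t^2)\big)\ge0 .$$
Lemma \ref{mono} completes (d).

On the top write $\ell,r$ for the values belonging to $\alpha(v)$. For $\alpha\le\alpha_*$,
$$(t_\alpha-t)\,dz=-\frac{\ell^2-(\alpha+\frac12)^2}{\ell}\Big(\frac{d\ell}{r_\alpha+r}+\frac{d\ln|\omega|+i\,d\varphi}{1+r_\alpha/r}\Big).$$
The numbers $r_\alpha$, $r$ and $r_\alpha/r$ lie in the closed first quadrant, and $\ell,|\omega|,\varphi$ increase. This gives (e) on the top.

The function $H=\Lambda+zt$ equals $|z|^2(1-t^2)$ on the bottom, is real on the vertical sides of $Q$, and has $\Im H=\Im r\ge0$ on the top. Hence $|z|^2(1-t^2)>H(iK')=2z_1$ on the bottom. For $z=\xi+i\lambda$ in the open first quadrant, $t_\alpha=a_1+ia_2$ solves
$$z(1-t_\alpha^2)-t_\alpha+\xi_\alpha/z=0 .$$
The real part of this equation is
\begin{equation}\label{realpart}
a_1=\xi(1-a_1^2+a_2^2)+2\lambda a_1a_2+\xi_\alpha\xi/|z|^2 .
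\end{equation}
So $a_1\ne0$, and $a_1>0$ by continuity from the positive axis. If $a_2=0$, the equation gives $\xi_\alpha=|z|^2(1-a_1^2)$ and $a_1=2\xi(1-a_1^2)$. This is impossible for $\alpha=0$; since $t_0(z)\sim z$ near $0$, we have $a_2>0$ for $\alpha=0$. On the bottom, where $\xi=t/(1-t^2)$, it would force $a_1>t$ and $1-a_1^2>(1-t^2)/2$, hence $\xi_\alpha>z_1$. So $a_2>0$ there for all $\alpha\le\alpha_*$. Then (\ref{realpart}) gives $a_1\ge\xi(1-a_1^2)$, that is, $a_1\ge t$. This proves (\ref{bot}).

Finally, on the right side $|y|=b\Delta(K'-h)$, and $w$ goes from $0$ to $-\frac12$. Two integrations by parts give
$$T-W=\tfrac12\ln b-\int y\,dt=\tfrac12-\int\ln|y|\,dw=\tfrac12+\tfrac12\ln b+bY=R(s).\qquad\qedhere$$
\end{proof}

Write $R=R(s)$. On the left side we also regard $W$ as a function of $\xi=z\in[z_1,z_0]$. Then $W'=t\in[s,1]$, $W(z_0)=\psi(z_0)$ and $W(z_1)=z_1-R$. Hence
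\begin{equation}\label{W}
W(\xi)<\psi(z_0)+s(\xi-z_0)\le\psi(\xi)\quad(\xi<z_0),\qquad W(\xi)<\xi-R\quad(\xi>z_1).
\end{equation}
Put $\Psi_\alpha=\Re g_\alpha(z)-W$ and $\Psi^\tau=\tau\Re z-W$. For $\alpha\le\alpha_*$ and $s\le|\tau|\le1$, let $v_\alpha$ and $v^\tau$ be the points of the left side where $\alpha(v)=\alpha$ and $t(v)=|\tau|$. Define the {\em weights}
$$p(\alpha)=\begin{cases}\Psi_\alpha(v_\alpha),&\alpha\le\alpha_*,\\ R,&\alpha\ge\alpha_*,\end{cases}\qquad
q(\tau)=\begin{cases}\max_\xi(\tau\xi-\psi(\xi)),&|\tau|\le s,\\ \Psi^{|\tau|}(v^\tau),&|\tau|\ge s.\end{cases}$$
They are continuous, $p(0)=q(0)=0$, and $q$ increases with $|\tau|$ to $q(1)=R$. A {\em contour} is a closed curve going once around the annulus $\Sigma/4K{\bf Z}$, from left to right.

\begin{lemma}\label{contours}
(i) For $|\tau|\le s$ we have $\Psi^\tau\le q(\tau)$ on the bottom. On the top, $\Psi^1\le R$ and $\Psi_\alpha\le R$ for all $\alpha$.

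(ii) For $\alpha<\alpha_*$ we have $\Psi_\alpha\le p(\alpha)$ on the horizontal line through $v_\alpha$. Equality holds only at $v_\alpha$ and $v_\alpha+2K$, which are nondegenerate saddle points.

(iii) For $-1\le\tau\le-s$ there is a contour, continuous in $\tau$ and $s$ and of bounded length, on which $\Psi^\tau\le q(\tau)$. It meets $x=0$ only at $v=0$, and $x=2K$ only at $v^\tau+2K$. Equality holds only at the latter point, which is a nondegenerate saddle point, crossed horizontally, if $-1<\tau<-s$.
\end{lemma}

\begin{proof}
(i) This follows from (f). Here $\Re z\le T(z)$ by (\ref{ck}) and $e^{nz}=\sum c_k(z)$.

(ii) The function $\partial_x\Psi_\alpha=\Re((t_\alpha-t)z')$ is harmonic inside $Q$ and continuous on $Q$. It vanishes on the left side, and is nonpositive on the top and bottom by (e). It is nonpositive on the right side too, since there $z'\le0$, $\Re t=0$ and $\Re t_\alpha\ge0$. So it is negative inside, and also on the open bottom. By (c), $\Psi_\alpha$ has a nondegenerate minimum at $v_\alpha$ along the imaginary axis. Now use the symmetries.

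(iii) We treat $|\tau|$ and then translate by $2K$. By (b), (d) and the maximum principle, $\partial_x\Re z<0$ inside $Q_2$. So the level set $\Re z=z(v^\tau)$ in $Q$ is an analytic arc from $v^\tau$ to the bottom, along which $\Im z$ increases. On this arc $d\Psi^{|\tau|}=\Im t\;d\Im z<0$. Continue along the bottom to $v=2K$; there $d\Psi^{|\tau|}=(|\tau|-t)\,d\Re z<0$. Reflect this path in the imaginary axis. Nondegeneracy follows from (c).
\end{proof}

\section{Distance distributions at the LP rate}

Call a probability measure $\sigma$ on the inner products of ${\bf M}_n$ {\em feasible} if it is supported in $[-1,s]\cup\{1\}$ and $S_k:=\int\Phi_k\,d\sigma\ge0$ for all $k$. Then $S_k\le S_0=1$. Put $\sigma_1=\sigma(\{1\})$. We have
\begin{equation}\label{F}
F(z):=\sigma_1e^{nz}+\int_{\tau\le s}e^{nz\tau}d\sigma(\tau)=\sum_kS_kc_k(z).
\end{equation}
We consider sequences $\sigma=\sigma^{(n)}$ and pass to subsequences freely.

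The {\em tail} of (\ref{F}) consists of the terms with $k>\alpha_\infty n$. In Example 1 take $\alpha_\infty=1/2$ and use $\sum\binom nkS_k=2^n\sigma_1$ and $|\omega|<1$. In Example 2 take a large constant $\alpha_\infty$ and use $\sum_{k>j}|c_k(z)|\le\sum_{k>j}|nz|^k/k!$. In both cases, on the top,
$$e^{-nW}\sum_{k>\alpha_\infty n}S_k|c_k(z)|\le\sigma_1e^{nR}+e^{-n}.$$
The {\em load} of any other term is its coefficient times $e^{n\cdot{\rm weight}}$. The total load is
$${\cal L}=\sigma_1e^{nR}+\int_{\tau\le s}e^{nq(\tau)}d\sigma+\sum_{k\le\alpha_\infty n}S_ke^{np(k/n)}\ge1 .$$

We have $U(v+2K)=U(v)+i\pi\vartheta$ with $\vartheta$ real. Choose $\vartheta_n\in[0,2)$ with $n\vartheta-\vartheta_n\in2{\bf Z}$, and put
$$m(v)=\exp\big(-nU(v)+i\pi\vartheta_nv/2K\big).$$
This function has period $2K$, is positive for imaginary $v$, and satisfies $|m|\asymp e^{-nW}$. We shall multiply (\ref{F}), at $z=z(v)$, by $m$ and integrate over a contour. By Lemma \ref{contours}, each term has its own contour, on which its product with $m$ is at most $e^{o(n)}$ times its load. For the tail and for $\alpha\ge\alpha_*$ this contour is the top.

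\begin{theorem}\label{load}
If $\sigma$ is feasible, $\eta\ge0$ and $\sigma_1\le e^{-n(R-\eta)+o(n)}$, then ${\cal L}\le e^{n\eta+o(n)}$.
\end{theorem}

\begin{proof}
Suppose that $n^{-1}\ln{\cal L}\to\beta>\eta$. Call a value of $\tau$ or $\alpha$ {\em light} if, for some $\gamma>0$, some neighborhood of it carries load at most $e^{n(\beta-\gamma)}$ for all large $n$.

\medskip

\noindent{\bf Step 1:} {\em Residues.} Let $z_1<\xi<z_0$, and let $v_0$ be the point of the left side with $z(v_0)=\xi$. Integrate (\ref{F}) along the bottom against $m(v)\cot(\pi(v-v_0)/4K)$. Move each term to its own contour, with a detour of radius $1/n$ around $v_0$ if necessary. The terms whose contours pass above $v_0$ leave residues. So their signed sum at $z=\xi$ has modulus at most ${\cal L}e^{nW(\xi)+o(n)}$. By (\ref{F}) the same is true of the remaining terms. Repeating this with the pole at $v_0+2K$, we obtain
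\begin{align}
\int_{-t(v_0)<\tau\le s}e^{\pm n\xi\tau}d\sigma&\le{\sum}'S_kc_k(\xi)+e^{n(\beta+W(\xi))+o(n)},\label{A}\\
{\sum}''S_kc_k(\xi)&\le\sigma_1e^{n\xi}+e^{n(\beta+W(\xi))+o(n)}.\label{B}
\end{align}
Here $\sum'$ runs over $\alpha<\alpha_*$ with $z(v_\alpha)\ge\xi$, and $\sum''$ over all other $k$. With the plus sign, (\ref{A}) holds for the integral over all $\tau\le s$.

The function $g_\alpha-\psi$ is nondecreasing on the positive axis, and $S_k\le\min(1,{\cal L}e^{-np(\alpha)})$. So a term of $\sum'$ is at most
$$\exp n\big(\psi(\xi)+\min(\beta,p(\alpha))-(\psi-W)(z(v_\alpha))+o(1)\big).$$
By (\ref{W}), $p(0)=0$ and compactness, there is $\gamma_0>0$, independent of $\xi$, such that $\sum'\le e^{n(\beta+\psi(\xi)-\gamma_0)+o(n)}$.

\medskip

\noindent{\bf Step 2:} {\em Light values.} If $\psi'(z_1)<|\tau|<s$, take $\xi$ with $\psi'(\xi)=|\tau|$. Then $\xi|\tau|-q(\tau)=\psi(\xi)>W(\xi)$, so $\tau$ is light by (\ref{A}). If $|\tau|=s$, take $\xi$ close to $z_0$. Then $\xi s-q(s)$ exceeds both $W(\xi)$ and $\psi(\xi)-\gamma_0$, so $\tau$ is light again.

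For $\xi'$ slightly larger than $z_1$ we have $\xi'-R<\psi(\xi')$. Hence (\ref{A}) gives $F(\xi')\le e^{n(\beta+\psi(\xi')-\gamma)}$ with $\gamma>0$. For $0\le\xi\le z_1$ we have $F(\pm\xi)/c_0(\xi)\le F(\xi')/c_0(\xi')$. So all $\tau$ with $|\tau|\le\psi'(z_1)$ are light.

If $z_1\le\xi_\alpha<z_0$, take $\xi=\xi_\alpha$, or take $\xi$ slightly larger than $z_1$ when $\alpha=\alpha_*$. Then $g_\alpha(\xi)-R>W(\xi)$; for $\alpha=\alpha_*$ this holds because $t_{\alpha_*}>t$. Also $g_\alpha(\xi)>\xi-(\beta-\eta)$. So $\alpha$ is light by (\ref{B}).

By the definition of ${\cal L}$, $F(z_0)\le\sigma_1e^{nz_0}+{\cal L}e^{n\psi(z_0)}$. By (\ref{W}) this is at most $e^{n(\beta-R+z_0-\gamma)}$ with $\gamma>0$. Since $F(\xi)e^{-n\xi}$ is nonincreasing and $F(\xi)\ge S_kc_k(\xi)$, every $\alpha\le\alpha_\infty$ with $\xi_\alpha\ge z_0$ is light. Since $F(-z_0)\le F(z_0)$, the value $\tau=-1$ is light.

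\medskip

\noindent{\bf Step 3:} {\em Signs.} By compactness, all but an exponentially small part of the load lies on compact sets of values $\alpha\in[0,\alpha_*)$ and $\tau\in(-1,-s)$. Integrate (\ref{F}) against $m\chi$, where $\chi(v)=\frac12+\cos(\pi v/2K)$. For imaginary $v$ we have $\chi(v+2K)<0$ and $\chi(v)>|\chi(v+2K)|$.

Apply Laplace's method, using Lemma \ref{contours} and (\ref{ck}), uniformly on these compact sets. The integral of $c_km\chi$ is $\chi(v_\alpha)+(-1)^k\chi(v_\alpha+2K)+o(1)$ times a positive number $e^{np(\alpha)+o(n)}$. The integral of $e^{nz\tau}m\chi$ is $\chi(v^\tau+2K)+o(1)$ times a positive number $e^{nq(\tau)+o(n)}$. So these terms contribute positively to the right side of (\ref{F}) and negatively to the left side. Their total size is $e^{n\beta+o(n)}$, and all other terms are exponentially smaller. This is a contradiction.
\end{proof}

\begin{theorem}\label{bias}
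Let $\sigma$ be feasible, with $\sigma_1\le e^{-nR+o(n)}$.

(i) $F(\xi)=e^{n\psi(\xi)+o(n)}$ for $0\le\xi\le q(s)$, and $F(-\xi)\le F(\xi)$.

(ii) Let $z_*=z(x_*)$, where $0<x_*\le K$ and $\Re z_*<q(s)$. Then there are $z_n\to z_*$ with $|F(z_n)|\ge e^{n\psi(\Re z_*)-o(n)}$.
\end{theorem}

\begin{proof}
(i) We have $F(\xi)\ge c_0(\xi)$. The upper bound follows from Theorem \ref{load}, since $\xi\tau-q(\tau)\le\psi(\xi)$ for all $\tau$.

(ii) Suppose not. Then, along a subsequence, $|F(z)|\le e^{n(\psi(\Re z)-\gamma)}$ in a neighborhood of $z_*$ and $\bar z_*$, with $\gamma>0$. By Theorem \ref{load} the set $|\tau|\ge s$ has mass at most $e^{-nq(s)+o(n)}$. So, after shrinking $\gamma$ and the neighborhood, the same bound holds there for $G(z)=\int_{[-s',s]}e^{nz\tau}d\sigma$, for every $s'\in(s,1)$.

We shall use the curve belonging to a parameter $s'$ slightly larger than $s$, in the coordinate $\zeta=e^{i\pi v/2K}$. The bottom is then the unit circle, and the left side lies in $(0,1]$. Remove from the unit circle two small conjugate open arcs around the points corresponding to $\pm x_*$. We choose them so that their closures are mapped into the above neighborhood for all $s'$ near $s$. Two closed arcs remain, $\Gamma_+\ni1$ and $\Gamma_-\ni-1$, and $\Re z\ge0$ on $\Gamma_+$. Let $\Gamma$ be the union of $\Gamma_-$, the segment $[-1,0]$, and a closed disc centered at $0$, of radius less than $1$, which contains the top for all $s'$ near $s$.

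The complement of $\Gamma_+\cup\Gamma$ is connected. By Runge's theorem there is a real polynomial close to $1/\zeta$ on $\Gamma_+$ and to $-(\zeta-1)^{-2}$ on $\Gamma$. Let $\Pi$ be its product with $(\zeta-1)^2$. Then, for some $c>0$,
$$\Pi(1)=\Pi'(1)=0,\qquad\Re\Pi<0\ \mbox{ on }\Gamma_+\setminus\{1\},\qquad\Re\Pi<-2c\ \mbox{ on }\Gamma .$$
Integrate (\ref{F}) against $me^{n\varepsilon\Pi}$, with $m$, weights and contours taken for $s'$. We first fix a small $\varepsilon>0$, uniformly for $s'$ near $s$, and then choose $s'$. By Theorem \ref{load} the total load for $s'$ is at most $e^{n\eta+o(n)}$, where $\eta=|R(s')-R(s)|$. We take $\eta<\varepsilon c/4$ and $\varepsilon\max_{|\zeta|\le1}|\Pi|<\gamma/2$. There are three kinds of terms.

\medskip

{\em Terms with $\alpha<\alpha_*$ and $\Pi\ge-c$ at $v_\alpha$.} These $\alpha$ stay away from $\alpha_*$. For small $\varepsilon$ the nondegenerate saddle $v_\alpha$ moves slightly along the imaginary axis. It remains the strict maximum on its horizontal line for $|x|\le K$. The other half of the line contributes exponentially less, since $\Re\Pi<-2c$ near $v_\alpha+2K$. So the integral of each such term is nonnegative. For $k=0$ the saddle stays at $v=0$, because $\Pi'(1)=0$, and the integral is $e^{o(n)}$.

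{\em The other $k$, the tail, $\tau=1$, and $\tau<-s'$.} On the contour of such a term, the weight is attained only at points where $\Re\Pi\le-c$. By compactness, for small $\varepsilon$, the factor $e^{n\varepsilon\Pi}$ lowers the bound on the whole contour by $e^{-n\varepsilon c/2}$. The total is exponentially small.

{\em The terms forming $G$.} We integrate these together along the bottom. On the two removed arcs the integrand is at most $e^{-n\gamma/2+o(n)}$. On $\Gamma_-$ it is at most $e^{n(\eta-2\varepsilon c)+o(n)}$. On $\Gamma_+$ use Theorem \ref{load} for $s$ itself. It gives $|G(z)|\le e^{n\tilde\psi(\Re z)+o(n)}$, where $\tilde\psi(\xi)=\max_{\tau\le s}(\xi\tau-q(\tau))$. For $\xi\ge0$ we have $\tilde\psi\le\psi$, strictly when $\psi'(\xi)>s$, and in particular at $\zeta=1$. So $\tilde\psi-\psi+\varepsilon\Re\Pi<0$ on all of $\Gamma_+$, and this part is exponentially small too.

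\medskip

Thus the integral of the right side of (\ref{F}) is at least $e^{-o(n)}$, while that of the left side is exponentially small. This is a contradiction.
\end{proof}

\section{Codes cannot attain the LP rate}

We write ${\rm e}(a)=e^{ina}$ and call a positive quantity {\em large} if it is at least $e^{-o(n)}$.

\medskip

\noindent{\bf 5-A. Sums of code points.} Fix $\theta_0>0$. A sequence of probability measures $\mu$ on ${\bf S}^{d-1}$ is {\em spread} if there is $\tau\in[0,0.01]$ such that
$$\Ex_{x,x'\sim\mu}\,e^{n\theta(\ip x{x'}-\tau)}\le e^{n\theta^2/2+o(n)}\qquad\mbox{for }|\theta|\le\theta_0 .$$

\begin{lemma}\label{sums}
Let $\mu$ be spread, and let $r\ge1/\theta_0$ be a fixed integer. Let $x_1,\dots,x_r$ be independent with law $\mu$, and let $X=x_1-x_2+\dots\pm x_r$. There is an event ${\cal G}$, whose complement has exponentially small probability, such that $|X|^2\le2r$ on ${\cal G}$ and
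$$\sup_{a\in{\bf R}^d}\Ex\,{\bf 1}_{\cal G}\,e^{-n|X-a|^2/4}\le(Cr^{-0.45})^n$$
for large $n$. The constant $C$ depends only on $\theta_0$.
\end{lemma}

\begin{proof}
Let $\epsilon_j=(-1)^{j-1}$ and $X_j=\sum_{i\le j}\epsilon_ix_i$. Let $N$ be an independent Gaussian vector with covariance $I/n$. Let $p_j$ be the density of $V_j=X_j+N$. Put $j_0=\lceil1/\theta_0\rceil$ and $\gamma=10^{-5}r^{-2}$.

Call $x$ {\em regular} if $\Ex_{x'}e^{n\theta(\ip x{x'}-\tau)}\le e^{n(\theta^2/2+\gamma)}$ for $\theta=\pm0.01/r$ and for $\theta=\pm1/(j+1)$, $j_0<j\le r$. By Markov's inequality the irregular points have exponentially small measure. For a fixed regular $x$ and these $\theta$,
\begin{equation}\label{mgf}
\Ex\,e^{n\theta\ip x{V_j}}\le\exp n\big(0.01|\theta|+(j+1)\theta^2/2+j\gamma\big),
\end{equation}
and the same holds with $X_j$ in place of $V_j$. Take $\theta=\pm0.01/r$. Then, outside an exponentially small event, all $x_j$ are regular, and all $|\ip{x_j}{V_{j-1}}|$ and $|\ip{x_j}{X_{j-1}}|$ are at most $0.02$. In that case $|X|^2\le2r$, and $(x_j,V_j)$ lies in
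$$T_j=\{(x,V):\ x\mbox{ is regular},\ \epsilon_j\ip xV\ge0.98\}.$$
For $j>j_0$, (\ref{mgf}) with $\theta=\epsilon_j/(j+1)$ shows that $T_j$ has measure at most $e^{-0.46n/(j+1)}$ under the product law $\mu(dx)\,p_j(V)\,dV$.

The true law of $(x_j,V_j)$ is $\mu(dx)\,p_{j-1}(V-\epsilon_jx)\,dV$. Comparing the two laws, as is usual in information theory, we get
$${\bf P}\big[(x_j,V_j)\in T_j,\ p_{j-1}(V_{j-1})\le e^{0.45n/(j+1)}p_j(V_j)\big]\le e^{-0.01n/(j+1)} .$$
Also $p_{j_0}\le(n/2\pi)^{d/2}$. So, outside an exponentially small event,
$$|N|\le2,\qquad p_r(V_r)\le(n/2\pi)^{d/2}(C_1r^{-0.45})^n,\qquad C_1=C_1(\theta_0).$$
Let ${\cal G}$ be the set of tuples with $|X|^2\le2r$ for which these two inequalities have conditional probability at least $1/2$. If $|N|\le2$, then $e^{-n|X-a|^2/4}\le e^ne^{-n|V_r-a|^2/8}$. Integrating this against the bound for $p_r$ proves the lemma.
\end{proof}

\begin{lemma}\label{sieve}
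Let $\Theta$ be a real $3\times3$ matrix, acting on $({\bf R}^d)^3$, whose singular values are at least $1/\rho$, where $\rho\ge1$. Let $\pi_0$ be a positive measure on the ball of radius $\rho$ in $({\bf R}^d)^3$, of mass at most $1$. Suppose that $\int e^{-n|u-a|^2/4}d\pi_0(u)\le D$ for all $a$. Then
$$\Big|\iint{\rm e}(\ip u{\Theta u'})\,d\pi_0(u)\,d\pi_0(u')\Big|\le e^n\,(\rho^6|\det\Theta|)^{d/2}\,D .$$
\end{lemma}

\begin{proof}
Orthogonal changes of $u$ and of $u'$ preserve the hypotheses on the two measures. So we may assume that $\Theta$ is diagonal and positive. Consider one real coordinate, with diagonal entry $\varsigma$. Put
$$\theta=\frac1{\varsigma\rho^2}\le1,\quad\omega=n\varsigma(1+\theta^2),\quad\phi_u(x)=\Big(\frac\omega{\pi\theta}\Big)^{1/4}e^{-\omega(x-u)^2/2\theta}.$$
Gaussian integration gives $\int\phi_u\phi_{u'}=e^{-\omega(u-u')^2/4\theta}\le e^{-n(u-u')^2/4}$ and
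$$\sqrt{\frac\omega{2\pi}}\iint\phi_u(x)\phi_{u'}(x')e^{i\omega xx'}dx\,dx'=\sqrt{\frac{2\theta}{1+\theta^2}}\;{\rm e}(\varsigma uu')\,e^{-n(u^2+u'^2)/2\rho^2}.$$
Take the product over all $3d$ coordinates. The function $\int e^{n|u|^2/2\rho^2}\phi_u\,d\pi_0(u)$ has squared $L^2$ norm at most $e^nD$. Now use Plancherel's theorem and $2\theta/(1+\theta^2)\ge\theta$.
\end{proof}

\medskip

\noindent{\bf 5-B. Reweighting a code.} Suppose that Theorem \ref{main} fails. Then, along a subsequence, there are $s$-codes ${\cal C}$ with $|{\cal C}|\ge e^{nR-o(n)}$. Let $\mu$ be the uniform measure on ${\cal C}$. Unlabelled expectations refer to $\mu$, and $F(z)=\Ex\,e^{nz\ip x{x'}}$.

Let $\Omega(x,x')$ be a positive semidefinite matrix on ${\cal C}$, with entries in $[0,1]$ and large mean. Weight the pairs by $\Omega$. By the Schur product theorem the resulting distribution of inner products is feasible, and $\sigma_1\le e^{-nR+o(n)}$. So for every $z_*$ as in Theorem \ref{bias} there are $z_n\to z_*$ with
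\begin{equation}\label{her}
\big|\Ex\,\Omega(x,x')e^{nz_n\ip x{x'}}\big|\ge e^{n\psi(\Re z_*)-o(n)}.
\end{equation}
Put $\theta_0=q(s)/2$ and $z(K)=i\lambda_*$. By Theorem \ref{bias}(i), $\mu$ is spread, with $\tau=0$.

\begin{lemma}\label{triangle}
Let $\xi+i\lambda=z(x_*)$, where $0<x_*<K$, $\xi<\theta_0$ and $\psi'(\xi)\le0.01$. Let $A\subset{\cal C}$ have large measure. Then there are a spread measure $\mu'$ on ${\cal C}$, a function $f$ with $|f|=1$, and numbers $\lambda_n\to\lambda$ such that the kernel
$$L(y,y')=\Ex_{x,x'\sim\mu'}\,f(x)\overline{f(x')}\,{\rm e}\big(-\lambda_*\ip yx+\lambda_n\ip x{x'}+\lambda_*\ip{x'}{y'}\big)$$
has $\Ex\,{\bf 1}_A(y)|L(y,y)|$ large.
\end{lemma}

\begin{proof}
Let ${\cal K}:L^2(A,\mu)\to L^2(\mu)$ be the operator with kernel ${\rm e}(\lambda_*\ip xy)$. Apply (\ref{her}) with $\Omega={\bf 1}_A\otimes{\bf 1}_A$ and $z_n=i\lambda_*+\varepsilon_n$, $\varepsilon_n\to0$. The expansion
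$$e^{n\varepsilon_n\ip xy}=\sum_j\frac{(n\varepsilon_n)^j}{j!}\ip{x^{\otimes j}}{y^{\otimes j}}$$
bounds the left side of (\ref{her}) by $e^{n|\varepsilon_n|}\|{\cal K}\|$. So $\|{\cal K}\|$ is large.

Now take $\Omega(x,x')=|\Ex_y{\bf 1}_A(y)\,{\rm e}(\lambda_*\ip{x'-x}y)|^2$. This matrix is positive semidefinite, and its mean is $\tr({\cal K}{\cal K}^*)^2\ge\|{\cal K}\|^4$. So (\ref{her}) holds for it, with some $z_n=\xi_n+i\lambda_n\to\xi+i\lambda$.

For a standard Gaussian vector $g$,
$$e^{n\xi_n\ip x{x'}}=e^{-n\xi_n}\,\Ex_g\,e^{\sqrt{n\xi_n}\ip g{x+x'}}.$$
Let $\mu_g$ be the probability measure proportional to $e^{\sqrt{n\xi_n}\ip gx}\mu$. Then there is a probability law $\pi$ for $g$ such that
$$e^{n\xi_n\ip x{x'}}\mu(x)\mu(x')=F(\xi_n)\,\Ex_{g\sim\pi}\,\mu_g(x)\mu_g(x').$$
Let $L_{g,y_1}$ be the kernel of the lemma with $\mu'=\mu_g$ and $f(x)={\rm e}(\lambda_*\ip x{y_1})$. Expand $\Omega$ as an average over $y,y_1$. Then (\ref{her}) and Theorem \ref{bias}(i) show that $\Ex_{g\sim\pi}\Ex_{y_1,y}{\bf 1}_A(y)|L_{g,y_1}(y,y)|$ is large. Since $|L|\le1$, the inner average is large on a set of $g$ of large $\pi$-measure.

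With $\tau=\psi'(\xi)$ and $|\theta|\le\theta_0$, Theorem \ref{bias}(i) and $\psi''\le1$ give
$$\Ex_{g\sim\pi}\Ex_{x,x'\sim\mu_g}e^{n\theta(\ip x{x'}-\tau)}=e^{-n\theta\tau}F(\xi_n+\theta)/F(\xi_n)\le e^{n\theta^2/2+o(n)}.$$
Apply Markov's inequality on a grid of values $\theta$ with step $1/n$. It shows that the above set contains a point $g$ for which $\mu_g$ is spread. Finally choose the best $y_1$.
\end{proof}

\medskip

\noindent{\bf 5-C. Proof of Theorem \ref{main}.} Choose two distinct points $x_*$ close to $K$. By Theorem \ref{curve}(b) their frequencies $\lambda_0,\lambda_1$ differ, and $\delta=|\lambda_0-\lambda_1|$ can be as small as we wish.

Apply Lemma \ref{triangle} to $\lambda_0$ and $A={\cal C}$, obtaining $\mu_0$ and $L_0$. Then $|L_0(y,y)|$ is uniformly large on a set $A$ of large measure. Apply the lemma to $\lambda_1$ and this set, obtaining $\mu_1$ and $L_1$. Put $L=L_0\overline{L_1}$. Then $\Ex|L(y,y)|$ is large. So there is a set $A'$ for which $\eta=|\Ex\,{\bf 1}_{A'}(y)L(y,y)|$ is large.

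We pass from the diagonal of $L$ to all its entries. We have $L(y,y')=\ip{{\cal A}k_{y'}}{k_y}$, where $k_y(x_0,x_1)={\rm e}(\lambda_*\ip{x_0-x_1}y)$ is a unit vector of $L^2(\mu_0\otimes\mu_1)$, and ${\cal A}$ has Hilbert--Schmidt norm $1$. Take an eigenbasis of $\Ex\,{\bf 1}_{A'}k_yk_y^*$. The eigenvalues satisfy $\rho_i\ge0$ and $\sum\rho_i\le1$. By H\"older's inequality,
$$\eta\le\sum\rho_i|{\cal A}_{ii}|\le\Big(\sum\rho_i^2|{\cal A}_{ii}|^2\Big)^{1/4}\Big(\sum\rho_i\Big)^{1/2}\Big(\sum|{\cal A}_{ii}|^2\Big)^{1/4}.$$
Hence
$$\Ex\,{\bf 1}_{A'}(y){\bf 1}_{A'}(y')|L(y,y')|^2=\sum_{i,j}\rho_i\rho_j|{\cal A}_{ij}|^2\ge\eta^4 .$$
The factor $\overline L$ is an average of products of unimodular functions of $y$ and of $y'$. Replace it by the best such product, and expand the other factor $L$. Let $u=(y,x_0',x_1')$ and $u'=(y',x_0,x_1)$ be independent, with law $\mu\otimes\mu_0\otimes\mu_1$. We obtain functions $f_1,f_2$, bounded by $1$, with
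$$\big|\Ex\,f_1(u)f_2(u')\,{\rm e}(\ip u{\Theta u'})\big|\ge\eta^4,\qquad
\Theta=\begin{pmatrix}0&-\lambda_*&\lambda_*\\ \lambda_*&\lambda_0&0\\ -\lambda_*&0&-\lambda_1\end{pmatrix}+o(1).$$
Note that $|\det\Theta|=\lambda_*^2\delta+o(1)$ and $\|\Theta\|\le3\lambda_*$. So the singular values of $\Theta$ are at least $\delta/18$.

Let $r$ be the least even integer exceeding $(18/\delta)^2$. For small $\delta$ we have $r\ge1/\theta_0$. Let ${\bf X}$ and ${\bf X}'$ be independent alternating sums of $r$ independent copies of $u$. Jensen's inequality for the $r$-th power, applied once in each variable, removes $f_1$ and $f_2$ and gives
$$\Ex\,{\rm e}(\ip{\bf X}{\Theta{\bf X}'})\ge\eta^{4r^2}=e^{-o(n)}.$$

On the other hand, the three components of ${\bf X}$ are independent, and Lemma \ref{sums} applies to each. Discarding its exceptional events changes the last expectation by an exponentially small amount. Lemma \ref{sieve}, with $\rho^2=6r$ and $D=(Cr^{-0.45})^{3n}$, bounds what remains by
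$$\big(C'\delta^{1/2}\,r^{3/2-1.35}\big)^{n}\le\big(C''\delta^{1/5}\big)^n$$
for large $n$. The constants $C',C''$ depend only on $s$. For small $\delta$ the right side is exponentially small. This contradiction proves Theorem \ref{main}. \hfill$\Box$

\section{New upper bounds for kissing numbers and one-sided kissing numbers}

The kissing number $k(n)$ is the largest size of a $1/2$-code on ${\bf S}^{n-1}$. The one-sided kissing number $B(n)$ is the largest size of such a code in a closed hemisphere. Since $B(n)\le k(n)\le2B(n)$, the two have the same exponent. Theorem \ref{main} with $s=1/2$ gives the following.

\begin{theorem}
There is an absolute constant $c>0$ such that for all large $n$
$$B(n)\le k(n)\le e^{(R(1/2)-c)n},\qquad R(1/2)=0.2749027991\ldots$$
\end{theorem}

The table compares the upper bounds for $\limsup n^{-1}\ln B(n)$. The earlier values are taken from \cite{Sal}.

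\begin{center}
\begin{tabular}{|l||l|}
\hline
Kabatiansky and Levenshtein \cite{KL} & $0.277913\ldots$\\
\hline
OpenAI \cite{OAI}, level two & $0.27491$\\
\hline
Optimal LP bound, equal to $SDP_0$ \cite{Mus,Sal} & $0.2749027991\ldots$\\
\hline
This paper & $0.2749027991\ldots-c$\\
\hline
\end{tabular}
\end{center}

Three limitations remain. We have not computed $c(s)$, and the value given by this proof is presumably very small. The result is asymptotic, so it does not change the known bounds in small dimensions. Finally, for binary codes of relative distance at most $1/2-1/\pi$ the LP rate belongs to another branch of Salmon's formula. Our curve does not cover that range, and we do not know whether the LP rate is attained there.

\end{document}
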